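# On the Deterministic Complexity of Distributed Edge Coloring and Matching

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ghaffari, Kuhn, and Maus [STOC '17] traced the gap between randomized and deterministic algorithms in the LOCAL model to splitting and rounding problems. The gap is now known to be polylogarithmic. Still, for each of the four classic problems (maximal independent set, $(\Delta+1)$-vertex coloring, maximal matching, and $(2\Delta-1)$-edge coloring), the best published deterministic bound is $\tilde O(\log^{5/3}n)$ rounds, while simple randomized algorithms need $O(\log n)$.

We show that $(2\Delta-1)$-edge coloring can be solved deterministically in $\tilde O(\log n)$ rounds on all graphs. The same time suffices for $(3/2+\varepsilon)\Delta$ colors, and for $(1+\varepsilon)\Delta$ colors when $\Delta\ge c_\varepsilon\log n$. For these two palettes, the round complexity is optimal up to $\operatorname{poly}\log\log n$ factors. The main ingredient is an algorithm that splits the edges of a graph almost evenly into polynomially many parts, in nearly the time needed for two parts.

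By a separate argument, we also compute a maximal matching deterministically in $O(\log\Delta\cdot\log n)$ rounds, and in $\tilde O(\log^{3/2}n)$ rounds.

## 1 Introduction & Related Work

How much randomness helps in solving a graph problem locally is one of the oldest questions in distributed computing. It is usually posed in Linial's LOCAL model [Lin92]. The network is a simple $n$-node graph $G=(V,E)$ of maximum degree $\Delta$. In each synchronous round, neighbors exchange messages of unbounded size, and at the end every node outputs its part of the solution. Four problems have served as the benchmarks of the area: maximal independent set (MIS), $(\Delta+1)$-vertex coloring, maximal matching, and $(2\Delta-1)$-edge coloring. All four have had $O(\log n)$-round randomized algorithms since the 1980s [Lub86, ABI86]. Throughout, $\tilde O(\cdot)$ hides $\operatorname{poly}\log\log n$ factors.

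**The Cost of Determinism:** Ghaffari, Kuhn, and Maus [GKM17] showed that a polylogarithmic deterministic algorithm for a basic splitting problem would give one for all four problems. Rozhoň and Ghaffari [RG20] then proved that such algorithms exist. What remains is the quantitative question of whether deterministic algorithms can reach logarithmic time. Local rounding gives $O(\log^2\Delta\cdot\log n)$ rounds for the four problems [Fis17, GK21, FGG+23]. Combining it with clustering gives $\tilde O(\log^{5/3}n)$ rounds [GG23, GG24]. To the best of our knowledge, none of the four was known to be solvable in $\log^{1+o(1)}n$ deterministic rounds on general graphs.

**The Accumulation of Errors:** Existing deterministic algorithms split or round in about $\log\Delta$ successive halving steps. The errors of these steps multiply, so each step needs accuracy about $1/\log\Delta$. The number of steps and the accuracy each cost a factor of $\log\Delta$ in time. We avoid both factors for edge coloring by using a process that keeps correcting its own errors.

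### 1.1 Problem Definitions and Splitting Results

**Definition 1.1 (Multiway Degree Splitting).** An *$m$-splitting* of a graph assigns each edge to one of the *bins* $1,\dots,m$. The *load* $\ell_v(i)$ is the number of edges at node $v$ that are in bin $i$.

For large $\Delta$, random bins give loads of at most about $\Delta/m$ without any communication. Deterministic algorithms for $m=2$ are well studied [HKP01, GS17, GHK+17, MNS26]. Applying them recursively for $m=\Delta^{\Omega(1)}$ takes roughly $\log^2\Delta\cdot\log n$ rounds. Our main technical result removes the dependence on $\Delta$.

**Theorem 1.2.** *There is a constant $c$ such that, for $0<\varepsilon\le1$ and $\Delta\ge m^2(\varepsilon^{-1}\log n)^c$, an $m$-splitting with all loads at most $(1+\varepsilon)\Delta/m$ can be computed deterministically in $\varepsilon^{-O(1)}\cdot\tilde O(\log n)$ rounds.*

**Corollary 1.3.** *For $0<\varepsilon\le 1$, the edges of any graph can be partitioned deterministically in $\varepsilon^{-O(1)}\cdot\tilde O(\log n)$ rounds into $t$ subgraphs of maximum degree at most $d$, where*
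$$\Delta\le td\le(1+\varepsilon)\Delta\qquad\text{and}\qquad\min\{\Delta,\log n\}\le d\le(\varepsilon^{-1}\log n)^{O(1)}.$$

### 1.2 Implications for Edge Coloring

Corollary 1.3 reduces edge coloring to graphs of polylogarithmic degree, at almost no cost in colors. This leads to our main result.

**Theorem 1.4.** *For every constant $\varepsilon>0$, there are deterministic $\tilde O(\log n)$-round algorithms that compute a proper edge coloring with*

- *(a) $2\Delta-1$ colors;*
- *(b) at most $(3/2+\varepsilon)\Delta$ colors;*
- *(c) at most $(1+\varepsilon)\Delta$ colors, provided $\Delta\ge c_\varepsilon\log n$ for a suitable constant $c_\varepsilon$.*

Using fewer than $2\Delta-1$ colors requires $\Omega(\log_\Delta n)$ deterministic rounds [CHL+20]. Taking $\Delta=\Theta(\log n)$ shows that, for small $\varepsilon$, parts (b) and (c) are optimal as functions of $n$ up to $\operatorname{poly}\log\log n$ factors.

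For (a), the previous bounds were the two given above and $\operatorname{poly}\log\Delta+O(\log^*n)$ [BBKO22]. For (b), they were about $\log^2\Delta\cdot\log n$ [BMN+25] and $\tilde O(\log^2n)$, the latter even for list coloring [CD26]. For (c), the first polylogarithmic algorithm appeared in [GKMU18]. General derandomization [GHK18, GG24] gives $\tilde O(\log^2n)$ rounds; see also [BMV26].

### 1.3 Maximal Matching

**Theorem 1.5.** *A maximal matching can be computed deterministically in $O(\log\Delta\cdot\log n)$ rounds, and also in $\tilde O(\log^{3/2}n)$ rounds.*

This improves the bounds $O(\log^2\Delta\cdot\log n)$ of [Fis17] and $\tilde O(\log^{5/3}n)$ of [GG24]. Brandt et al. [BMN+25] solved matching in $O(\log n)$ rounds on bipartite graphs whose two sides have sufficiently different degrees. We show that the general problem reduces to $O(\log\Delta)$ such instances.

Our results leave part of the question open. We do not improve the bounds for MIS, vertex coloring, or list edge coloring. For maximal matching, a gap to the $\Omega(\log n/\log\log n)$ lower bound [BBH+19] remains.

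## 2 Computational Model and Known Tools

Nodes have unique $O(\log n)$-bit identifiers. They know $n$ and $\Delta\le n$, which only need to be upper bounds on the number of nodes and on the degrees. In particular, we may assume that $n$ exceeds any fixed constant. We write $\log$ for $\log_2$ and $\|\cdot\|$ for the Euclidean norm.

We often *split* a node into several virtual nodes that share its edges among them. Graphs obtained in this way from subgraphs of $G$ have at most $n^2$ non-isolated nodes. Any number of them can be simulated in parallel without overhead.

We use the following known results. All algorithms are deterministic unless stated otherwise.

**Fact 2.1 (Expanders, e.g. [Alo21]).** There is a constant $c_0$ such that for every $m$ there is a symmetric doubly stochastic $m\times m$ matrix $W$, with at most $c_0$ nonzero entries per row, that satisfies $\|Wx\|\le\|x\|/2$ for all $x\perp\mathbf 1$.

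**Fact 2.2 (Heavy Matchings [Har20]).** There is a constant $c_1\in(0,1]$ such that, in a graph of maximum degree at most $g\ge2$ with edge weights $w\ge0$, a matching of weight at least $c_1w(E)/g$ can be computed in $O(\operatorname{poly}\log g\cdot\log^*n)$ rounds.

Indeed, [Har20] approximates the maximum weight matching within a constant factor in this time, and the optimum is at least $w(E)/(2g)$.

**Fact 2.3 ([PR01]).** A maximal matching and a $(2\Delta-1)$-edge coloring can be computed in $O(\Delta+\log^*n)$ rounds.

**Fact 2.4 ([BMN+25]).**

- (i) For constant $\varepsilon>0$, a graph of maximum degree at most $d$ can be edge colored with at most $(3/2+\varepsilon)d$ colors in $O(\operatorname{poly}\log d\cdot\log n)$ rounds.
- (ii) In a bipartite graph with left degrees at least $4r$ and right degrees at most $r$, where $r\ge1$, a matching that covers the left side can be computed in $O(\log n)$ rounds.

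**Fact 2.5 ([GHK+17]).** For $0<\gamma\le1$, a graph of maximum degree at most $d$ has a $2$-splitting with loads at most $(1+\gamma)d/2+2$ that can be computed in $O(\gamma^{-2}\log n)$ rounds.

**Fact 2.6 ([HMN22, Dav23]).** For every $\varepsilon>0$ and every sufficiently large $d$, there is a *randomized* $\operatorname{poly}\log\log n$-round algorithm that, with probability at least $1-1/n$, edge colors an $n$-node graph of maximum degree $d$ with at most $(1+\varepsilon)d$ colors.

**Fact 2.7 (Weighted Defective Coloring [Kuh09, KS18]).** Given nonnegative edge weights and $p\ge2$, a node coloring with $p^{O(1)}$ colors can be computed in $O(\log p\cdot\log^*n)$ rounds, such that at every node the monochromatic edges carry at most a $1/p$ fraction of the incident weight.

This is stated for constant $p$ in [KS18]. Applying that case repeatedly to the monochromatic edges gives the form above.

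## 3 Overview of the Degree Splitting Proof

**Diffusion between bins.** We regard the bins as the vertices of an expander and let edges move between adjacent bins. If a few edges moved at random, the load vector of every node would drift towards the uniform vector, at a rate that does not depend on $m$. Deterministically, we select the moving edges as a heavy matching in a virtual graph of polylogarithmic degree. The weight of the matching secures a constant fraction of the drift. The fact that it is a matching limits the change at each single node.

**Reaching every node.** We measure progress by the sum of the $\lambda$-th powers of the imbalances of the nodes. To control the worst node we need $\lambda\approx\log n$, but such a large exponent only permits tiny steps. We therefore start with $\lambda=1$ and double it $O(\log\log n)$ times. Each value of $\lambda$ needs only $O(\log n)$ steps.

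**Reaching every bin.** Diffusion balances loads in the Euclidean norm, so a few bins of a node can remain badly overloaded. The node rejects the edges in those bins, and we try again with them. The number of repeatedly rejected edges falls doubly exponentially. This bounds all loads up to a $\operatorname{poly}\log\log n$ factor, and a second use of the expander removes that factor.

Diffusive load balancing is classical [Cyb89], though there the load moves between processors, whereas here it moves between colors. Splitting nodes into virtual nodes of low degree goes back to [HKP01]. The rejection scheme resembles collision protocols for balls and bins [Ste96].

## 4 Multiway Degree Splitting in Near-Logarithmic Time

**Theorem 1.2 (restated).** *There is a constant $c$ such that, for $0<\varepsilon\le1$ and $\Delta\ge m^2(\varepsilon^{-1}\log n)^c$, an $m$-splitting with all loads at most $(1+\varepsilon)\Delta/m$ can be computed in $\varepsilon^{-O(1)}\cdot\tilde O(\log n)$ rounds.*

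We prove the theorem in Section 4.3, using Lemmas 4.1 and 4.2. Both lemmas apply to any graph obtained from a subgraph of $G$ by splitting nodes. We may assume $2\le m\le n$, and all nodes use the same matrix $W$ from Fact 2.1.

### 4.1 Balancing Loads in the Euclidean Norm

The *deviation* of a node $v$ is the vector $x_v=\ell_v-\frac{\deg(v)}m\mathbf 1$. It is orthogonal to $\mathbf 1$, so $\|\ell_v\|^2=\|x_v\|^2+\deg(v)^2/m$.

**Lemma 4.1.** *There is a constant $c_2$ with the following property. Let $0<\delta\le1$, and let every node $v$ know a number $D_v\ge\max\{\deg(v),\,c_2m\delta^{-4}\log n\}$. Then an $m$-splitting with $\|x_v\|\le\delta D_v/\sqrt m$ for every $v$ can be computed in $\delta^{-O(1)}\cdot\tilde O(\log n)$ rounds.*

*Proof.* Ignore isolated nodes, so that there are at most $N=n^2$ nodes. Set
$$\kappa=2(c_0+1),\qquad\eta=\frac{\delta^2}4,\qquad\theta=\left\lceil\frac{40\kappa^2}{c_1\eta}\right\rceil^{-1},\qquad\rho=\frac{c_1\theta\eta}4 .$$
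Then $\rho=\Theta(\delta^4)$ and $10\kappa^2\theta^2\le\rho$. For the current splitting, define
$$q_v=\|x_v\|^2+\frac{D_v^2}m,\qquad Q_v=\frac{mq_v}{D_v^2},\qquad\Phi_\lambda=\sum_vQ_v^\lambda .$$
Note that $q_v\ge\|\ell_v\|^2$ and $\|x_v\|^2/q_v=1-1/Q_v$. Our goal is $Q_v\le1+\delta^2$ for all $v$.

Initially all edges are in bin $1$. There is one phase for each $\lambda=1,2,4,\dots$, up to the first power of two that is at least $\ln(3N)/\eta$. A phase consists of $\lceil\rho^{-1}\ln(9N)\rceil$ steps and uses the integer $g=\lambda/\theta$. We have $g=O(\delta^{-4}\log n)$, so for a suitable $c_2$ every node satisfies $D_v\ge mg$.

**One step.** Node $v$ assigns *prices* to the bins by the vector $p_v=(Q_v^\lambda/q_v)\,x_v$. Consider an edge $e=\{u,v\}$ in bin $i$. Among $j=i$ and the bins $j$ with $W_{ij}>0$, it picks a *target* $j$ that maximizes
$$p_u(i)+p_v(i)-p_u(j)-p_v(j).$$
Let $w_e\ge0$ be this maximum.

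For each bin $i$, node $v$ divides its edges in that bin among $\lceil\ell_v(i)/g\rceil$ virtual nodes of degree at most $g$. We compute a matching $M$ of the virtual graph by Fact 2.2, with the weights $w_e$. The edges of $M$ then move to their targets.

**The change at one node is small.** Let $y_v$ be the resulting change of $\ell_v$, which is also the change of $x_v$. Let $o(i)$ be the number of edges at $v$ that leave bin $i$. Since $M$ is a matching, $o(i)\le\ell_v(i)/g+1$. Using $D_v\ge mg$, we get
$$\|o\|\le\|\ell_v\|/g+\sqrt m\le2\sqrt{q_v}/g .$$
At most $\sum_{i:W_{ij}>0}o(i)$ edges at $v$ enter bin $j$. The vector of these sums has norm at most $c_0\|o\|$. Therefore $\|y_v\|\le\kappa\sqrt{q_v}/g$.

The step multiplies $Q_v$ by $1+z_v$, where $z_v=(2\langle x_v,y_v\rangle+\|y_v\|^2)/q_v$. As $g\ge\kappa$, we have $|z_v|\le3\kappa/g$, and so $|\lambda z_v|\le3\kappa\theta\le1$. Hence
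$$(1+z_v)^\lambda\le1+\lambda z_v+\lambda^2z_v^2\le1+\frac{2\lambda\langle x_v,y_v\rangle}{q_v}+10\kappa^2\theta^2 .$$
We multiply by $Q_v^\lambda$ and sum over $v$. By the definition of the weights, $\sum_v\langle p_v,y_v\rangle=-w(M)$. Thus the new potential satisfies
$$\Phi_\lambda'\le(1+\rho)\Phi_\lambda-2\lambda\,w(M).\tag{1}$$

**The matching is heavy.** The weight of an edge $\{u,v\}$ in bin $i$ is at least the average over a target $j$ drawn with probability $W_{ij}$. This average is the $i$-th entry of $(I-W)(p_u+p_v)$. Since $W$ is symmetric and $W\mathbf 1=\mathbf 1$, summing over the edges gives
$$\sum_ew_e\ge\sum_v\langle\ell_v,(I-W)p_v\rangle=\sum_v\frac{Q_v^\lambda}{q_v}\langle x_v,(I-W)x_v\rangle\ge\frac12\sum_vQ_v^\lambda\Big(1-\frac1{Q_v}\Big).$$
By Fact 2.2, $w(M)\ge(c_1/g)\sum_ew_e$. Substituting into (1) yields
$$\Phi_\lambda'\le\sum_vQ_v^\lambda\Big(1+\rho-c_1\theta\Big(1-\frac1{Q_v}\Big)\Big).$$
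If $Q_v\ge e^\eta$, then $1-1/Q_v\ge\eta/2$, and the factor multiplying $Q_v^\lambda$ is at most $1-\rho$. For all other nodes it is at most $1+\rho$. Writing $\Psi_\lambda=\sum_v(e^{-\eta}Q_v)^\lambda$, we conclude that
$$\Psi_\lambda'\le(1-\rho)\Psi_\lambda+2\rho N.\tag{2}$$

**Doubling the exponent.** We claim that every phase starts with $\Psi_\lambda\le9N^2$ and ends with $\Psi_\lambda\le3N$. The first phase starts in this way because $Q_v\le1+m$. If a phase starts in this way, then by (2) it ends with
$$\Psi_\lambda\le2N+9N^2e^{-\ln(9N)}=3N.$$
The next phase then starts with $\Psi_{2\lambda}\le\Psi_\lambda^2\le9N^2$. This proves the claim.

After the last phase, every node satisfies $Q_v\le e^\eta(3N)^{1/\lambda}\le e^{2\eta}\le1+\delta^2$. There are $O(\log(\delta^{-1}\log n))$ phases of $O(\delta^{-4}\log n)$ steps, and a step takes $\operatorname{poly}\log(\delta^{-1}\log n)$ rounds. ∎

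### 4.2 Bounding Every Load up to a Small Factor

**Lemma 4.2.** *There is a number $C=O((\log\log n)^3)$, with $C\ge2$, that has the following property. If every node $v$ knows a number $D_v\ge\max\{\deg(v),\,c_2m^2\log n\}$, then an $m$-splitting with $\ell_v(i)\le CD_v/m$ for all $v$ and $i$ can be computed in $\tilde O(\log n)$ rounds.*

*Proof.* Let $\beta_0=1$ and $\beta_{a+1}=\beta_a^2/2$. Let $J=O(\log\log n)$ be the first index with $\beta_J\le1/m$, and let $S=2J+1$. Each of the two ends of an edge has a *level* in $\{0,\dots,J\}$, initially $0$. We run $S$ stages on the edges that do not yet have a final bin. A stage consists of three steps.

1. Split each node $v$ into virtual nodes $(v,a)$, where $(v,a)$ takes the edges whose end at $v$ has level $a$.
2. Apply Lemma 4.1 with $\delta=1$. Use the degree bound $\beta_aD_v$ at $(v,a)$ for $a<J$, and the bound $D_v/m$ at $(v,J)$.
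3. Each $(v,a)$ *rejects* all its edges in bins where its load exceeds $4SD_v/m$, and raises the level of its end of these edges by one. An edge that is rejected at neither end keeps its bin for good.

We show by induction over the stages that at most $\beta_aD_v$ ends at $v$ ever reach level $a$. This is clear for $a=0$. As long as the statement holds, the bounds in step 2 are valid, and all of them are at least $D_v/m\ge c_2m\log n$. Hence, for $a<J$, the load vector of $(v,a)$ has squared norm at most $2\beta_a^2D_v^2/m$. The number of edges that $(v,a)$ rejects in one stage is therefore at most
$$\frac{2\beta_a^2D_v^2/m}{4SD_v/m}=\frac{\beta_{a+1}D_v}S .$$
There are only $S$ stages, so the statement is preserved. The node $(v,J)$ has degree at most $D_v/m$ and never rejects.

An edge can thus be rejected in at most $2J$ stages, so every edge receives a final bin. In each stage, each virtual node of $v$ adds at most $4SD_v/m$ to each final load of $v$. The lemma follows with $C=4S^2(J+1)$. ∎

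### 4.3 Bounding Every Load up to a Factor $1+\varepsilon$

*Proof of Theorem 1.2.* Let $\mu=\Delta/m$ and $\beta=\varepsilon/(4C)$. Let $s$ be the smallest integer with $C2^{-s}\le\beta$, and let $\delta=\beta c_0^{-s}$. Then $1/\delta=(C/\varepsilon)^{O(1)}$. For a large enough constant $c$, the hypothesis of the theorem gives $\Delta\ge c_2m^2\delta^{-4}\log n$ and $\mu\ge4/\varepsilon$. All degree bounds used below therefore meet the lower bounds required in Lemmas 4.1 and 4.2.

**Step 1: Placing most edges.** Apply Lemma 4.1 with $D_v=\Delta$. In each bin $i$ with $\ell_v(i)>\lceil\mu\rceil$, node $v$ marks $\ell_v(i)-\lceil\mu\rceil$ of its edges. In total, $v$ marks at most $\|x_v\|_1\le\sqrt m\,\|x_v\|\le\delta\Delta$ edges. Unmarked edges keep their bins, and their loads are at most $\lceil\mu\rceil$.

For every marked edge, call one endpoint that marked it the *tail*, and call the other endpoint the *head*. A node is the tail of at most $\delta\Delta$ edges, but it may be the head of up to $\Delta$ edges.

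**Step 2: Provisional bins.** In the graph of marked edges, split each node into a head copy with degree bound $\Delta$ and a tail copy with degree bound $\delta\Delta$. Lemma 4.2 gives *provisional* bins with loads at most $C\mu$ at head copies and at most $C\delta\mu$ at tail copies.

**Step 3: Heads fill their free space.** At node $v$, bin $j$ has $\lceil\mu\rceil$ slots, and each unmarked edge of $v$ in that bin occupies one. Since $m\lceil\mu\rceil\ge\Delta$, node $v$ has at least as many free slots as it has marked edges. It now handles the edges of which it is the head. While there are an unplaced such edge with provisional bin $i$ and a free slot in a bin $j$ with $(W^s)_{ij}>0$, it places the edge in that slot.

Suppose $U$ of these edges remain unplaced. Let $A$ be the set of their provisional bins, and let $B$ be the set of bins that still have a free slot. Then $U\le C\mu|A|$. At least $U$ slots remain free, so also $U\le2\mu|B|$. Because the process has stopped,
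$$0=\mathbf 1_A^{\mathsf T}W^s\mathbf 1_B\ge\frac{|A||B|}m-2^{-s}\sqrt{|A||B|}.$$
Thus $\sqrt{|A||B|}\le2^{-s}m$, and
$$U\le\mu\sqrt{2C|A||B|}\le C2^{-s}\Delta\le\beta\Delta .$$

The heads act without regard to the tails. However, each column of $W^s$ has at most $c_0^s$ nonzero entries. The placed edges with a given tail therefore put a load of at most $c_0^sC\delta\mu=\varepsilon\mu/4$ on each bin.

**Step 4: The remaining edges.** The unplaced edges form a graph of maximum degree at most $\beta\Delta+\delta\Delta\le2\beta\Delta$. Lemma 4.2 assigns them to bins with loads at most $2C\beta\mu=\varepsilon\mu/2$.

Every final load is at most $\lceil\mu\rceil+\varepsilon\mu/4+\varepsilon\mu/2\le(1+\varepsilon)\mu$. The running time is $\delta^{-O(1)}\cdot\tilde O(\log n)=\varepsilon^{-O(1)}\cdot\tilde O(\log n)$. ∎

*Proof of Corollary 1.3.* Let $\varepsilon'=\varepsilon/(16\log\log n)$ and $\tau=(\log n/\varepsilon')^c$. We may assume $\tau\ge\max\{2^8,\log n\}$. Start with $t=1$ and $d=\Delta$. While $d\ge\tau^2$, apply Theorem 1.2 to all current subgraphs in parallel, with accuracy $\varepsilon'$ and $m=\lfloor d^{1/4}\rfloor$. This is allowed because $m^2\tau\le d$.

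An iteration replaces $t$ by $mt$ and $d$ by $(1+\varepsilon')d/m$. The new value of $d$ is at least $d^{3/4}\ge\tau$ and at most $4d^{3/4}\le d^{7/8}$. There are thus at most $8\log\log n$ iterations. Each multiplies $td$ by $1+\varepsilon'$, so in the end $td\le e^{\varepsilon/2}\Delta\le(1+\varepsilon)\Delta$. ∎

## 5 Edge Coloring in Near-Logarithmic Time

**Theorem 1.4 (restated).** *For constant $\varepsilon>0$, one can edge color in $\tilde O(\log n)$ rounds with (a) $2\Delta-1$ colors, (b) $(3/2+\varepsilon)\Delta$ colors, and (c) $(1+\varepsilon)\Delta$ colors if $\Delta\ge c_\varepsilon\log n$.*

It suffices to prove (b) and (c) for small $\varepsilon$, and with $O(\varepsilon)$ in place of $\varepsilon$.

### 5.1 Coloring Graphs of Any Degree

*Proof of Theorem 1.4 (a) and (b).* Apply Corollary 1.3. Color the $t$ subgraphs in parallel by Fact 2.4(i), using disjoint palettes. Since $d\le\operatorname{poly}\log n$, this takes $\tilde O(\log n)$ rounds. It uses at most $(3/2+\varepsilon)td\le(3/2+O(\varepsilon))\Delta$ colors, which proves (b).

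If $\Delta\ge4$, then $7\Delta/4\le2\Delta-1$, so (a) follows from (b). If $\Delta\le3$, we use Fact 2.3. ∎

### 5.2 Coloring with $(1+\varepsilon)\Delta$ Colors

We split the graph further into subgraphs of constant degree and color most of each one. Node weights, used as in [GKMU18], spread the uncolored edges evenly. The next lemma combines two standard techniques: running an algorithm with a false network size [CP19], and local conditional expectations [GHK18].

**Lemma 5.1.** *For every $\varepsilon>0$ there is an integer $d_0$ such that the following holds for each fixed integer $d\ge d_0$. In a graph of maximum degree at most $d$ with nonnegative edge weights, one can in $O(\log^*n)$ rounds properly color a set of edges carrying at least a $1-\varepsilon$ fraction of the weight, using at most $(1+\varepsilon)d$ colors.*

*Proof.* Let $T(\nu)=\operatorname{poly}\log\log\nu$ be the running time of the algorithm of Fact 2.6 on $\nu$ nodes. Fix a constant $\nu\ge1/\varepsilon$ so large that $d^{2T+7}\le\nu$, where $T=T(\nu)$. In $O(\log^*n)$ rounds, label the nodes with $1,\dots,\nu$ so that nodes within distance $2T+5$ get different labels [Lin92]. Consider running the randomized algorithm with these labels as identifiers and with $\nu$ as the network size.

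Call an edge *bad* if it gets no color from the palette or has the same color as an adjacent edge. This event is determined by the nodes within distance $T+2$ of the edge. These nodes have distinct labels. By adding a star and isolated nodes, we can extend the subgraph they induce to a legal $\nu$-node input. Hence each edge is bad with probability at most $1/\nu\le\varepsilon$.

Now process the labels in order. Each node with the current label fixes its random string so that the conditional expected weight of the bad edges does not increase. No edge depends on two nodes with the same label, so these nodes can act simultaneously. After $O(1)$ rounds all strings are fixed, and we leave the bad edges uncolored. ∎

*Proof of Theorem 1.4 (c).* Take $d_0\ge\max\{20,5/\varepsilon\}$ as in Lemma 5.1, and apply Corollary 1.3. If $c_\varepsilon$ is large enough, the resulting bound $d$ is at least $d_0$.

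**Reaching constant degree.** While $d\ge2d_0$, halve every subgraph by Fact 2.5 with $\gamma=\varepsilon/\log\log n$. This doubles $t$ and replaces $d$ by $(1+\gamma)d/2+2$, which lies between $d/2$ and $0.6d$. There are thus $O(\log\log n)$ halvings, and they take $\tilde O(\log n)$ rounds in total.

Each halving multiplies $td$ by $1+\gamma+4/d$, and the terms $4/d$ sum to at most $5/d_0\le\varepsilon$. After rounding $d$ down, we have
$$d_0\le d<2d_0,\qquad td\le(1+O(\varepsilon))\Delta,\qquad t\ge\Delta/(2d_0).$$

**Coloring in batches.** Let $B=\lceil\varepsilon^{-1}\ln n\rceil$. For large $c_\varepsilon$ we have $t\ge B$, so we can group the subgraphs into $B$ batches of at most $2t/B$ subgraphs each. A node then has at most $h=2td/B$ edges in a batch.

We process the batches in order. Let $u_v$ count the edges at $v$ that earlier batches left uncolored, and let $\Phi=\sum_v2^{u_v/h}$. Give each edge $\{v,v'\}$ of the current batch the weight $2^{u_v/h}+2^{u_{v'}/h}$. Apply Lemma 5.1 to all subgraphs of the batch in parallel, each with a new palette.

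The batch has total weight at most $h\Phi$, so its uncolored edges have weight at most $\varepsilon h\Phi$. Since $2^z\le1+z$ for $z\in[0,1]$, the potential grows by at most $\varepsilon\Phi$. In the end, $\Phi\le n(1+\varepsilon)^B\le e^{2\varepsilon B}$. Hence $u_v\le3\varepsilon Bh=6\varepsilon td$ for every $v$.

Finally, we color the remaining edges with at most $12\varepsilon td$ new colors, using part (a). In total we use at most $(1+13\varepsilon)td=(1+O(\varepsilon))\Delta$ colors. The batches take $O(\log n\cdot\log^*n)$ rounds. ∎

## 6 Maximal Matching via Saturation

**Definition 6.1 (Saturation).** An *$r$-saturation instance* is a bipartite subgraph of $G$ with sides $A$ and $P$, in which nodes of $A$ have degree at least $4r$ and nodes of $P$ have degree at most $r$. A solution is a matching that covers $A$.

**Definition 6.2 (Clustering).** An *$(R,K)$-clustering*, where $R\ge1$, is a partition of $V$ into clusters such that any two nodes of a cluster are within distance $R$ in $G$, and every node has neighbors in at most $K$ clusters.

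**Theorem 1.5 (restated).** *A maximal matching can be computed in $O(\log\Delta\cdot\log n)$ rounds, and also in $\tilde O(\log^{3/2}n)$ rounds.*

*Proof.* We apply Lemma 6.3 below $O(\log\Delta)$ times to the graph induced by the unmatched nodes, until its degrees are below $32$. We then finish with Fact 2.3. Solving all saturation instances by Fact 2.4(ii) gives the first bound.

For the second bound, we first compute an $(R,K)$-clustering with $R=O(\sqrt{\log n})$ and $K=2^{O(\sqrt{\log n})}$. By Lemma 7.1, this takes $\tilde O(\log^{3/2}n)$ rounds. While the degree bound is at least $128K^2\ln n$, we solve the instances by Lemma 6.4. Each of these $O(\log n)$ halvings takes $O(\sqrt{\log n})$ rounds. Only $O(\sqrt{\log n})$ halvings remain, and each takes $O(\log n)$ rounds by Fact 2.4(ii). ∎

### 6.1 Reducing Maximal Matching to Saturation

**Lemma 6.3.** *Let $H\subseteq G$ have maximum degree at most $D\ge32$. With $O(\log^*n)$ rounds and $O(1)$ calls to $(D/16)$-saturation, one can compute a matching of $H$ after which every unmatched node has at most $D/2$ unmatched neighbors in $H$.*

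*Proof.* Give each pair of distinct nodes a weight equal to its number of common neighbors in $H$, plus $D$ if the two nodes are adjacent in $H$. The total weight at a node is at most $2D^2$. By Fact 2.7 with $p=1024$, we obtain a coloring with $O(1)$ colors in which the monochromatic weight at every node is at most $D^2/512$.

Let $r=D/16$. Call a node *crowded for $i$* if it has more than $r$ neighbors of color $i$. A node $v$ of color $i$ has at most $D/512$ neighbors of its own color. Each neighbor that is crowded for $i$ contributes at least $r-1\ge D/32$ to the monochromatic weight at $v$. Hence $v$ has at most $D/16$ such neighbors.

Process the colors in order. For color $i$, let $A$ consist of the unmatched nodes of color $i$ that have more than $D/2$ unmatched neighbors. Let $P$ consist of the unmatched nodes of other colors that are not crowded for $i$. A node of $A$ has at least $D/2-D/16-D/512\ge4r$ neighbors in $P$, and a node of $P$ has at most $r$ neighbors in $A$. We solve this instance and add the solution to the matching. From then on, all nodes of color $i$ satisfy the conclusion. ∎

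### 6.2 Solving Saturation with a Clustering

As in [GKM17, GG23], each cluster replaces a random experiment by a good outcome of it. Here no rounding between the clusters is needed afterwards.

**Lemma 6.4.** *Given an $(R,K)$-clustering, any $r$-saturation instance with $r\ge8K^2\ln n$ can be solved in $O(R)$ rounds.*

*Proof.* For $u\in P$ and a cluster $Z$ that contains $d_Z(u)\ge1$ of the neighbors of $u$ in the instance, let
$$\pi_u(Z)=\frac{d_Z(u)}{2r}+\frac1{2K}.$$
For fixed $u$, these numbers sum to at most $1$. Suppose each $u$ independently *offers* itself to at most one cluster, choosing $Z$ with probability $\pi_u(Z)$. For an edge $\{u,v\}$ with $v\in A\cap Z$, set $y_{uv}=1/(2r\pi_u(Z))$ if $u$ is offered to $Z$, and $y_{uv}=0$ otherwise. Then
$$\sum_vy_{uv}\le1,\qquad0\le y_{uv}\le K/r,\qquad\mathbb E[y_{uv}]=1/(2r).$$

Fix a cluster $Z'$ and a node $v\in A$ with a neighbor in $P\cap Z'$. Let $Y=\sum_{u\in P\cap Z'}y_{uv}$ and $\mu=\mathbb E[Y]$. Put $t=\mu/4+4(K/r)\ln n$, so that $t^2\ge4\mu(K/r)\ln n$. The Chernoff bound gives
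$$\Pr[Y<\mu-t]\le\exp\Big(-\frac{t^2r}{2K\mu}\Big)\le n^{-2}.$$
By a union bound, some choice of the offers of $P\cap Z'$ gives $Y\ge3\mu/4-4(K/r)\ln n$ for all such $v$. Every cluster finds and fixes such a choice in $O(R)$ rounds.

Summing over the at most $K$ clusters that contain neighbors of $v\in A$, we get
$$\sum_uy_{uv}\ge\frac34\cdot\frac{4r}{2r}-\frac{4K^2\ln n}r\ge1 .$$
For each cluster $Z$, the values $y$ therefore certify Hall's condition between $A\cap Z$ and the nodes offered to $Z$. Each cluster computes a matching that covers $A\cap Z$ in $O(R)$ further rounds. Different clusters use disjoint sets of nodes. ∎

## 7 Computing the Clustering

In this section we prove the clustering result used above. The construction, including its head starts and its recursion, is due to Ghaffari and Grunau [GG24] and builds on [MPX13]. We give a complete proof for the parameters we need.

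**Lemma 7.1.** *An $\big(O(\sqrt{\log n}),2^{O(\sqrt{\log n})}\big)$-clustering can be computed in $\tilde O(\log^{3/2}n)$ rounds.*

### 7.1 Deterministic Sampling

An indexed family $\mathcal S$ of subsets of $V$ is *$L$-local* if each set is known to a node that is within distance $L$ of all its members. The next lemma is a single step of local rounding [GK21, FGG+23].

**Lemma 7.2.** *Let $\mathcal S$ be $L$-local and $p\ge2$. Suppose each set $S$ comes with numbers $a_{S,v}\ge0$ for $v\in S$, and each node $v$ knows a real number $h_v$. In $Lp^{O(1)}\log^*n$ rounds, one can compute signs $\sigma_v\in\{\pm1\}$ with*
$$\sum_vh_v\sigma_v+\sum_S\Big(\sum_{v\in S}a_{S,v}\sigma_v\Big)^2\le\sum_S\Big(\sum_{v\in S}a_{S,v}^2+\frac1p\Big(\sum_{v\in S}a_{S,v}\Big)^2\Big).$$

*Proof.* When the squares on the left are expanded, a pair $\{v,v'\}$ of distinct nodes gets the coefficient $w_{vv'}=2\sum_{S\ni v,v'}a_{S,v}a_{S,v'}$. Apply Fact 2.7 to these weights. Whatever the signs, the monochromatic pairs contribute at most $\frac1p\sum_S(\sum_va_{S,v})^2$.

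Process the colors in order. Node $v$ chooses $\sigma_v$ so that $\sigma_v(h_v+\sum_{v'}w_{vv'}\sigma_{v'})\le0$, where $v'$ ranges over the nodes of earlier colors. The linear terms and the bichromatic pairs then contribute at most $0$ in total. ∎

**Lemma 7.3.** *Let $q\ge2$ be an integer, let $b\ge20q^2$, and let $b'=(1/2+1/q)b$. Let $\mathcal S$ be an $L$-local family of sets with $2^{b'}<|S|\le2^b$. In $Lbq^{O(1)}\log^*n$ rounds, one can compute $X\subseteq V$ such that all but a $2^{-2b}$ fraction of the sets satisfy $1\le|S\cap X|\le2^{b'}$.*

*Proof.* Set
$$M=2^{b/2},\quad\Gamma=2^{b/(2q)},\quad\lambda=8q,\quad a=\frac1{2\lambda},\quad p=512\lambda^2,\quad T=\lceil128\lambda^2b\rceil .$$
Then $2^{b'}=M\Gamma^2$, $\Gamma\ge p$, $\Gamma^\lambda=2^{4b}$, and $(1+2/p)^T\le2^b$.

Each node has a value $z_v$, initially $1$, and is *active* while $z_v<M$. In each of $T$ steps, every active node multiplies its value by $1+a\sigma_v$, for signs chosen below. We output the set $X$ of nodes that are no longer active.

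Let $z(S)=\sum_{v\in S}z_v$ and $r_S=z(S)/|S|$. A set is discarded as soon as $r_S\notin[1/\Gamma,\Gamma]$. For the remaining sets, define
$$f_S=r_S^\lambda+r_S^{-\lambda},\qquad g_S=\frac1{|S|}\sum_{\text{active }v\in S}\sqrt{z_v}.$$
Let $\alpha=(\sqrt{1+a}+\sqrt{1-a})/2\le1-a^2/8$. After $t$ steps, the potential is the sum of $(1+2/p)^{-t}f_S+\alpha^{-t}g_S$ over the remaining sets. Initially it is $3|\mathcal S|$.

**The potential need not increase.** The new value of $g_S$ is at most $\alpha g_S$ plus a linear form in the signs. For $|y|\le a$, Taylor's theorem gives $(1+y)^{\pm\lambda}\le1\pm\lambda y+3\lambda^2y^2$. So the new value of $f_S$ is at most $f_S$, plus a linear form in the signs, plus
$$f_S\Big(\sum_{\text{active }v\in S}\frac{z_v\sigma_v}{z(S)}\Big)^2 .$$
For a remaining set we have $z(S)\ge M\Gamma$, and thus $z_v/z(S)\le1/p$ for active $v$. Apply Lemma 7.2 to all linear and square terms of the new potential. Their total is then at most $\sum_S(1+2/p)^{-(t+1)}\cdot2f_S/p$. Hence the potential does not increase, even before any set is discarded.

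**Counting failures.** Discarding a set lowers the potential by at least $2^{-b}\Gamma^\lambda=2^{3b}$. A set that remains to the end satisfies $|S\cap X|\le\Gamma|S|/M\le2^{b'}$. If such a set misses $X$, then $g_S\ge r_S/\sqrt M\ge2^{-b/2}$. Since $\alpha^{-T}\ge e^{4b}$, it then contributes at least $2^{3b}$ to the final potential. In total, at most $3\cdot2^{-3b}|\mathcal S|\le2^{-2b}|\mathcal S|$ sets fail. ∎

### 7.2 Clustering via Recursive Head Starts

*Proof of Lemma 7.1.* Let $J=\lceil\frac12\log\log n\rceil$ and $L=5\cdot2^J+2$. For $0\le j\le J$, let $b_j=(1/2+1/J)^j\log n$. Then $2^jb_j\le e^2\log n$ and $b_j\ge\frac12\sqrt{\log n}$. As $n$ is large, we have $b_j\ge20J^2$ and $2^{b_j}\ge4(L+1)$.

Consider a function $s:V\to\mathbb N$, a node $u$, and a distance $i\le L$. Among the nodes at distance exactly $i$ from $u$, let $T_s(u,i)$ be the set of those with the largest value of $s$. Call $u$ *$j$-good for $s$* if all its sets $T_s(u,i)$ have size at most $2^{b_j}$.

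**The recursion.** The procedure $\mathrm{Refine}(j,s,U)$ takes a set $U$ of nodes that are $j$-good for $s$. If $j=J$, it declares the nodes of $U$ *served* by this call. Otherwise it does the following twice.

1. Let $U'$ be the set of unserved nodes of $U$. Apply Lemma 7.3, with $q=J$ and $b=b_j$, to those sets $T_s(u,i)$ with $u\in U'$ that have more than $2^{b_{j+1}}$ elements. Let $X$ be the result.
2. Let $s'=2s+\mathbf 1_X$, and let $U''$ consist of the nodes of $U'$ none of whose sets failed. Call $\mathrm{Refine}(j+1,s',U'')$.

The set $T_{s'}(u,i)$ equals $T_s(u,i)\cap X$ if this intersection is nonempty, and equals $T_s(u,i)$ otherwise. The nodes of $U''$ are therefore $(j+1)$-good for $s'$.

We claim that a call at depth $j$ leaves at most a fraction $\varphi_j=2^{-b_j}/4$ of $U$ unserved. This is trivial for $j=J$. By downward induction, one repetition leaves unserved at most a fraction
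$$(L+1)2^{-2b_j}+\varphi_{j+1}\le2\varphi_{j+1}$$
of $U'$. Two repetitions leave at most a fraction $4\varphi_{j+1}^2\le\varphi_j$ of $U$. Since $\varphi_0<1/n$, the call $\mathrm{Refine}(0,0,V)$ serves every node.

At depth $j$, Lemma 7.3 is used $2^{j+1}$ times. The total time is $\sum_j2^{j+1}b_jL\cdot\operatorname{poly}\log\log n=\tilde O(\log^{3/2}n)$.

**The clusters.** There are $2^J$ calls at depth $J$, each with a function $s<2^J$. A node $v$ served by such a call picks a *center* $x$ that minimizes $\operatorname{dist}(v,x)-5s(x)$. Nodes with the same call and the same center form a cluster. Comparing $x$ with $v$ itself shows $\operatorname{dist}(v,x)\le5\cdot2^J$. Hence $R=O(\sqrt{\log n})$.

Fix a node $w$ and a call that serves some neighbor $u$ of $w$. Let $v$ be any neighbor of $w$ served by this call, and let $x$ be its center. Since $\operatorname{dist}(u,v)\le2$, the distance $i=\operatorname{dist}(u,x)$ is at most $L$. Every $x'$ at distance $i$ from $u$ satisfies $\operatorname{dist}(v,x')\le\operatorname{dist}(v,x)+4$. If $s(x')>s(x)$, node $v$ would thus have preferred $x'$ to $x$. Hence $x\in T_s(u,i)$.

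As $u$ is $J$-good for $s$, this call accounts for at most $(L+1)2^{b_J}$ of the clusters next to $w$. Summing over the calls gives $K\le2^J(L+1)2^{b_J}=2^{O(\sqrt{\log n})}$. ∎
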